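\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[1]{\langle #1\rangle}

\title{Non-Gaussian Scaling Limits of the Heavy-Tailed Membrane Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify the scaling limit of the clamped interface with energy $\sum V(\Delta\phi(x))$ in every dimension $d\ge2$, for even, strictly monotone potentials with $yV'(y)\to1+\alpha$ and $0<\alpha<2$. The limit depends on $V$ only through $\alpha$. Its Laplacian is $\alpha$-stable white noise conditioned to annihilate all harmonic polynomials. This field is purely atomic, yet its smooth averages have finite variance, and it is neither Gaussian nor stable. We also find the limit law of the maximum and a necessary and sufficient condition for the infinite volume limit to exist. For $V(y)=\beta\log(1+y^2)$ and $d\ge5$, the condition gives a roughening transition at $\beta=(d-1)/(d-2)$.
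\end{abstract}

\section{Introduction}

Let $d\ge2$, let $D\subset\R^d$ be a bounded convex open set containing the origin, and put $\Lambda_L=L\overline D\cap\Z^d$. This article concerns the membrane model on $\Lambda_L$, the random field $\phi\in\R^{\Z^d}$ with law
\[
\mathrm{MM}_L(d\phi)=\frac1{Z_L}\exp\Big(-\sum_{x\in\cl\Lambda_L}V(\Delta\phi(x))\Big)\prod_{x\in\Lambda_L}d\phi(x)\prod_{x\notin\Lambda_L}\delta_0(d\phi(x)).
\]
Here $\Delta\phi(x)=\sum_{y\sim x}(\phi(y)-\phi(x))$, and $\cl\Lambda_L$ consists of $\Lambda_L$ and its neighbors.

For symmetric, smooth, uniformly convex $V$, Thoma \cite{T21} showed that the large scale fluctuations of $\phi$ are Gaussian. We show that the same model contains a one-parameter family of other universality classes. They arise from potentials of logarithmic growth, which are necessarily non-convex. The basic example is $V(y)=\beta\log(1+y^2)$ with $1/2<\beta<3/2$. In this example both the scaling exponent and the limit field vary with the inverse temperature $\beta$.

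As in \cite{T21}, we work with the Laplacian field $\eta=\Delta\phi$. It is an i.i.d.\ field with density proportional to $e^{-V}$, conditioned to be orthogonal to every function that is discrete harmonic on $\Lambda_L$. The number of constraints is of order $L^{d-1}$. For a Gaussian field the conditioning is a linear projection. For a heavy-tailed field, the macroscopic fluctuations come from a few very large values of $\eta$, and the constraints forbid any one of these values to occur alone. The conditioning therefore changes the law of the large values, and its effect survives in the limit as a non-linear interaction.

\subsection{Background and Motivation}

For quadratic $V$, the scaling limit of the membrane model was found in \cite{CDH19}. The maximum was treated in \cite{S20} for $d=4$ and in \cite{CCH16} for $d\ge5$. For non-quadratic $V$, the case $d=1$ with finite variance is covered by \cite{CD09}. In \cite{T21}, Gaussian approximation in $d\ge2$ and the infinite volume limit in $d\ge5$ are proved for uniformly convex $V$ through the Helffer--Sj\"ostrand equation. Sellke \cite{Se24} proved tail bounds, and hence localization in $d\ge5$, when $V'(y)\ge\min(\eps y,(1+\alpha)/y)$ for some $\alpha>2$. We know of no earlier scaling limit in $d\ge2$ when $e^{-V}$ has infinite variance.

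The closest heavy-tailed result is due to Cipriani, Hazra and Ruszel \cite{CHR18}. They consider the divisible sandpile odometer on the torus, whose Laplacian is an i.i.d.\ field minus its empirical mean, and obtain an $\alpha$-stable limit. There the field is a linear function of independent variables, up to an additive constant. Theorem~\ref{t.structure} shows that the clamped Gibbs measure has a limit of a different kind.

Several of our tools come from work on gradient models. Gaussian mixture potentials were introduced there in \cite{BK07,BS11}, and the FKG property of the mixing variables was observed in \cite{B21}. Sellke \cite{Se24} used it to dominate monotone potentials by Gaussian fields with i.i.d.\ variances. Buchholz, Cotar and Schweiger \cite{BCS26} wrote $e^{-V}$ as a mixture of strongly log-concave functions, and proved convergence to the Gaussian free field for a class of non-convex potentials of quadratic growth. We use a mixture of the same kind. Domination by independent variables gives tightness in our problem, but it does not give the correct limit. The main work below is to obtain upper and lower comparisons that match.

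\subsection{Statement of Main Results}

Throughout, $V$ is even, continuous, and $C^1$ on $(0,\infty)$. We assume that, for some $\alpha\in(0,2)$,
\begin{equation}\label{e.assumption}
\inf_{0<y\le R}\frac{V'(y)}y>0\quad\text{for all }R<\infty,\qquad \lim_{y\to\infty}yV'(y)=1+\alpha.
\end{equation}
Examples are $\frac{1+\alpha}2\log(1+y^2)$ and $(1+\alpha)\log(1+|y|)$. The probability density $p\propto e^{-V}$ is regularly varying with index $-1-\alpha$. Define $c_\alpha$ by $c_\alpha\int_\R(1-\cos y)|y|^{-1-\alpha}dy=1$. For large $L$, let $a_L$ be the largest solution of
\[
L^da_L\,p(a_L)=c_\alpha .
\]
Then $a_L$ is regularly varying with index $d/\alpha$.

Let $G$ be the fundamental solution of $-\Delta$ on $\R^d$, with $G(x)=-\frac1{2\pi}\log|x|$ if $d=2$. Let $\Gamma$ be the fundamental solution on $\Z^d$ for which $\Gamma-G$ vanishes at infinity. Set
\[
\Gamma_L=\Gamma+\1_{d=2}\,\tfrac1{2\pi}\log L .
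\]

\begin{theo}[Infinite Volume Limit]\label{t.infinite}
Let $(\omega(x))_{x\in\Z^d}$ be i.i.d.\ with density $p$. If $\ell=o(L)$, the total variation distance between the restrictions of $\Delta\phi$ and $\omega$ to $[-\ell,\ell]^d$ tends to zero. If
\begin{equation}\label{e.criterion}
\sum_{y\in\Z^d\setminus\{0\}}\PP\big(|\omega(0)|>|y|^{d-2}\big)<\infty,
\end{equation}
then the finite dimensional distributions of $\phi$ converge to those of $-\Gamma*\omega$. If \eqref{e.criterion} fails, then $|\phi(0)|\to\infty$ in probability.
\end{theo}

Condition \eqref{e.criterion} holds if $\alpha(d-2)>d$ and fails if $\alpha(d-2)<d$. In particular, for $\alpha\le1$ the interface is delocalized in every dimension. For $V=\beta\log(1+y^2)$ with $1/2<\beta<3/2$, it is localized exactly when $d\ge5$ and $\beta>(d-1)/(d-2)$.

Our principal result is the scaling limit. Let $\cP_n$ be the space of harmonic polynomials on $\R^d$ of degree at most $n$, and let $\cP=\bigcup_n\cP_n$. For $f\in L^\alpha(D)$, define
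\begin{equation}\label{e.Phin}
\Phi_n(f)=\frac{\int_{\cP_n}\exp\big(-\int_D|f+u|^\alpha\big)\,du}{\int_{\cP_n}\exp\big(-\int_D|u|^\alpha\big)\,du}.
\end{equation}
By Fourier inversion, this is the characteristic functional of symmetric $\alpha$-stable white noise on $D$ conditioned to annihilate $\cP_n$.

\begin{theo}[Scaling Limit]\label{t.scaling}
The limit $\Phi=\lim_n\Phi_n$ exists and is the characteristic functional of a linear process $(\xi(f))_{f\in L^\alpha(D)}$. For every $k>d/2$, the rescaled interface
\[
\overline\phi_L=\frac1{a_LL^2}\sum_{x}\phi(x)\,\delta_{x/L}
\]
converges in law in $H^{-k}(\R^d)$ to the field $\Psi$ given by $\Psi(\chi)=-\xi(G*\chi)$ for $\chi\in C_c^\infty(\R^d)$.

If $\alpha(d-2)<d$, then in addition the finite dimensional distributions of $a_L^{-1}L^{d-2}\phi(\lfloor Lx\rfloor)$, $x\in D$, converge to those of $\Psi(x):=-\xi(G(x-\cdot))$.
\end{theo}

The scaling exponent is thus $2-d+d/\alpha$. Setting $\alpha=2$ in \eqref{e.Phin} gives a Gaussian functional, and the exponent becomes the familiar $2-d/2$. For $\alpha<2$ the limit has the following properties.

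\begin{theo}[Structure of the Limit]\label{t.structure}
\leavevmode
\begin{enumerate}
\item[(i)] The process $\xi$ can be realized as $\xi(f)=\sum_i\xi_if(x_i)$, with convergence in probability. Almost surely, the random points $x_i$ are distinct and dense in $D$, and all weights $\xi_i$ are non-zero. Moreover, $\xi(u)=0$ for every $u\in\cP$.
\item[(ii)] If $\chi\in C_c^\infty(\R^d)$ does not vanish identically on $D$, then $\Psi(\chi)\neq0$ almost surely, $\E|\Psi(\chi)|^d<\infty$, and $\Psi(\chi)$ is not Gaussian. Hence it is not stable of any index.
\item[(iii)] If $\alpha(d-2)<d$ and $x\in D$, then $\Psi(x)\ne0$ almost surely.
\end{enumerate}
\end{theo}

So $\Psi=-\sum_i\xi_iG(\cdot-x_i)$ is a sum of point potentials that cancel exactly outside $\overline D$. It is a random analogue of the series of Wolff \cite{Wo21}. The atoms also determine the highest point of the interface.

\begin{theo}[Maximum]\label{t.max}
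In every dimension $d\ge2$, the variable $\max_x\phi(x)/(a_L\Gamma_L(0))$ converges in law to $\max_i(-\xi_i)$, which is almost surely positive and finite.
\end{theo}

\begin{remark}
We do not treat $\alpha\ge2$ or non-monotone potentials, and the proofs give no rate of convergence.
\end{remark}

\subsection{Notation and Proof Outline}

Write $b_L=a_L^2$, let $g_s$ be the centered Gaussian density of variance $s$, and let $\inner{\cdot,\cdot}$ be the inner product of $\R^{\cl\Lambda_L}$. Let $\cH_L\subset\R^{\cl\Lambda_L}$ be the space of functions with $\Delta h=0$ on $\Lambda_L$. Summation by parts shows that $\phi\mapsto\eta=\Delta\phi$ is a bijection onto $E_L:=\cH_L^\perp$. Thus $\eta$ has density proportional to $\prod_xp(\eta(x))$ on $E_L$, and
\begin{equation}\label{e.phirep}
\phi(x)=-\sum_y\Gamma_L(x-y)\eta(y).
\end{equation}
Let $m(ds)=c_\alpha's^{-1-\alpha/2}ds$ on $(0,\infty)$, with $c_\alpha'$ fixed by the two equivalent identities
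\begin{equation}\label{e.m}
\int(1-e^{-st^2/2})\,m(ds)=|t|^\alpha,\qquad\int g_s(y)\,m(ds)=c_\alpha|y|^{-1-\alpha}.
\end{equation}
We say that a probability measure $\rho$ on $[0,\infty)$ has \emph{intensity} $c$ if for large $s$ it has a density asymptotic to $c\,(c_\alpha'/c_\alpha)s^{-1/2}p(\sqrt s)$. In that case $L^d\rho((tb_L,\infty))\to c\,m((t,\infty))$ for every $t>0$.

For random vectors or random measures, or for their laws, $X\preceq Y$ means that there is a coupling with $X\le Y$. Constants $c,C$ may depend on $d,D,V$ and on the parameter $\delta$ introduced below, but not on $L$. We use Karamata's theorem and Potter's bounds \cite[Section 1.5]{BGT} freely. The facts we need about discrete harmonic functions are collected in Section~\ref{s.append}.

In Section~\ref{s.labels} we attach a random label to each site. Given the labels, $\eta$ lies between two Gaussian fields on $E_L$, with site variances $\sigma^-\le\sigma^+$. The conditional law of these variances at one site is bounded in terms of a weighted extremal problem for harmonic functions, which is monotone in the other variances.

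In Section~\ref{s.reference} we bound $\sigma^+$ from above by keeping only the constraints in $\cP_n$. These reference systems have explicit limits, which decrease with $n$. Their limit as $n\to\infty$ defines $\xi$.

The lower bound is harder, since the neglected constraints could suppress large values altogether. Section~\ref{s.sampling} rules this out by induction over scales. It shows that the variances in any macroscopic region control every harmonic function there.

In Section~\ref{s.convergence} we apply this to the shell between $\lambda D$ and $D$, where $\lambda<1$. Once the shell is fixed, only finitely many constraints matter inside $\lambda D$, and we can bound $\sigma^-$ from below by a reference system on $\lambda D$. The limits on $D$ and $\lambda D$ differ by a dilation, so the two bounds meet as $\lambda\to1$. No mixing estimate is needed. The main theorems are deduced in Section~\ref{s.proofs}.

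\section{The Label Representation}\label{s.labels}

The following decomposition is proved in Section~\ref{s.append}. It says that all but a fraction $\delta$ of the tail of $p$ is a mixture of Gaussians, and that the rest is a mixture of log-concave densities of controlled width.

\begin{prop}\label{p.decomp}
For each $\delta\in(0,1/2)$ we can write $p=\int q_\theta\,\pi(d\theta)$, where $\pi$ is a probability measure and each $q_\theta$ is an even probability density. There are numbers $s_0,s_1>0$ and functions $\sigma^-(\theta)\le\sigma^+(\theta)$ with the following properties.
\begin{enumerate}
\item[(a)] We have $\sigma^+\ge s_1$, and $q_\theta/g_{\sigma^+}$ is log-concave.
\item[(b)] Either $q_\theta=g_{\sigma^-}$ with $\sigma^-\ge s_0$ and $\sigma^+=\max(\sigma^-,s_1)$, in which case we call $\theta$ Gaussian, or $\sigma^-=0$. In the second case, $q_\theta\le2g_{\sigma^+}$ whenever $\sigma^+>s_1$.
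\item[(c)] The law $\rho^-$ of $\sigma^-$ has intensity $1-\delta$, has a positive continuous density on $[s_0,\infty)$, and satisfies $\rho^-(\{0\})\ge\sqrt{1-\delta}$.
\item[(d)] Form $\rho^+$ from the law of $\sigma^+$ by doubling the weight of the non-Gaussian labels with $\sigma^+>s_1$ and taking the added mass from the atom at $s_1$. Then $\rho^+(\{s_1\})>0$, and $\rho^+$ has intensity $c^+=1+O(\delta)$.
\end{enumerate}
\end{prop}

Fix $\delta$. We realize $\eta$ together with labels $(\theta_x)_{x\in\cl\Lambda_L}$, with joint law proportional to
\[
\prod_xq_{\theta_x}(\eta(x))\,\pi(d\theta_x)\;d\eta,\qquad\eta\in E_L,
\]
and we write $\sigma^\pm_x=\sigma^\pm(\theta_x)$. For $s\in[0,\infty)^{\cl\Lambda_L}$ and $F\in\R^{\cl\Lambda_L}$, put
\[
\cV(F,s)=\min_{h\in\cH_L}\sum_zs_z(F(z)-h(z))^2,\qquad
W_x(s)=\min_{h\in\cH_L,\ h(x)=1}\ \sum_{z\ne x}s_zh(z)^2 .
\]
Both are increasing in $s$. Since $E_L=\cH_L^\perp$, finite dimensional duality gives
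\begin{equation}\label{e.dual}
\cV(F,s)=\max_{e\in E_L}\Big(2\inner{e,F}-\sum_z\frac{e(z)^2}{s_z}\Big),\qquad
\frac1{W_x(s)}=\min_{e\in E_L,\ e(x)=1}\ \sum_{z\ne x}\frac{e(z)^2}{s_z},
\end{equation}
where $0/0=0$ and $t/0=\infty$ for $t>0$. The minimizer in the second formula is a weighted version of the special profile of \cite[Section 4]{T21}.

\begin{lem}\label{l.given}
Conditionally on the labels, the following hold.
\begin{enumerate}
\item[(a)] We have $\eta=\eta^-+\eta'$, where the summands are independent and symmetric, and $\eta^-$ is Gaussian with $\Var\inner{\eta^-,F}=\cV(F,\sigma^-)$.
\item[(b)] We have $\Var\inner{\eta,F}\le\cV(F,\sigma^+)$. Every convex function of $\eta$ has expectation at most its expectation under independent centered Gaussians with variances $\sigma^+_x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E^-$ be the set of $e\in E_L$ that vanish at all sites with non-Gaussian labels. Decompose $E_L$ into $E^-$ and its orthogonal complement for the form $\sum_{\sigma^-_z>0}e(z)^2/\sigma^-_z$. The density of $\eta$ factorizes, and the factor on $E^-$ is Gaussian. With \eqref{e.dual}, this proves (a).

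Harg\'e's inequality \cite{H04} states that a centered measure with log-concave density relative to a centered Gaussian measure gives no larger expectation to convex functions. We apply it to the Gaussian measure on $E_L$ with density proportional to $\prod_xg_{\sigma^+_x}$. Under this measure $\inner{\eta,F}$ has variance $\cV(F,\sigma^+)$. Adding an independent centered Gaussian vector turns it into the unconditioned product measure, so Jensen's inequality gives the last claim.
\end{proof}

For a probability measure $\rho$ on $[0,\infty)$ and $W>0$, let $\rho_W$ be the probability measure proportional to $(1+s/W)^{-1/2}\rho(ds)$. Comparing likelihood ratios shows that $\rho_W\preceq\rho_{W'}\preceq\rho$ if $W\le W'$.

\begin{lem}\label{l.single}
Fix $x\in\cl\Lambda_L$, condition on $(\theta_z)_{z\neq x}$, and write $W^\pm=W_x(\sigma^\pm)$.
\begin{enumerate}
\item[(a)] The law of $\sigma^+_x$ is dominated by $\rho^+_{W^+}$.
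\item[(b)] If $W^->0$, the law of $\sigma^-_x$ on $(0,\infty)$ is at least $(1+s/W^-)^{-1/2}\rho^-(ds)$.
\item[(c)] The probability that $\sigma^-_x\ge s_0$ is at least a constant $c>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w(y)$ be the integral of $\prod_{z\ne x}q_{\theta_z}(\eta(z))$ over $\{\eta\in E_L:\eta(x)=y\}$. It is finite, because $\1_x\notin E_L$ and each $q_\theta$ has Gaussian decay. The conditional law of $\theta_x$ is proportional to $\ell(\theta)\pi(d\theta)$, where $\ell(\theta)=\int q_\theta w$. We claim that
\begin{equation}\label{e.w}
w(y)e^{y^2/2W^+}\ \text{is non-increasing in }|y|,\qquad w(y)e^{y^2/2W^-}\ \text{is non-decreasing in }|y|.
\end{equation}
Write $\eta=ye+\eta_0$ with $\eta_0(x)=0$, where $e$ is the minimizer in \eqref{e.dual}. For $s=\sigma^+$, minimality gives
\[
\sum_{z\ne x}\frac{\eta(z)^2}{\sigma^+_z}=\frac{y^2}{W^+}+\sum_{z\ne x}\frac{\eta_0(z)^2}{\sigma^+_z}.
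\]
So $w(y)e^{y^2/2W^+}$ is a marginal of an even log-concave function. It is therefore even and log-concave by Pr\'ekopa's theorem. For $s=\sigma^-$ with $W^->0$, the vector $e$ vanishes at the non-Gaussian sites other than $x$. By the symmetry $\eta_0\mapsto-\eta_0$,
\begin{equation}\label{e.cosh}
w(y)e^{y^2/2W^-}=\int\cosh\Big(y\sum_{z\ne x}\frac{e(z)\eta_0(z)}{\sigma^-_z}\Big)\prod_{z\ne x}q_{\theta_z}(\eta_0(z))\,d\eta_0 .
\end{equation}
This proves \eqref{e.w}.

Put $J(s)=\int g_sw$. This function is non-increasing, and $J(0)=w(0)$. The quantity $J(s)(1+s/W)^{1/2}$ is the mean of $w(y)e^{y^2/2W}$ under a centered Gaussian of variance $sW/(s+W)$. By \eqref{e.w}, it is non-increasing in $s$ for $W=W^+$ and non-decreasing for $W=W^-$. In particular $J(s)\ge w(0)(1+s/W^-)^{-1/2}$. Since $\ell\le w(0)$, part (b) follows.

For (a), both $q_\theta/g_{\sigma^+}$ and $w$ are non-increasing in $|y|$. Chebyshev's association inequality gives $\ell(\theta)\ge J(\sigma^+(\theta))$. For $t\ge s_1$ we therefore have
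\[
\int_{\{\sigma^+\le t\}}\ell\,d\pi\ge\int_{[s_1,t]}J\,d\rho^+,\qquad\int_{\{\sigma^+>t\}}\ell\,d\pi\le\int_{(t,\infty)}J\,d\rho^+ .
\]
The first inequality holds because $\rho^+$ arises from the law of $\sigma^+$ by moving mass to the right. The second follows from Proposition~\ref{p.decomp}(b). Hence $\sigma_x^+$ is dominated by the law proportional to $J\rho^+$. That law has a non-increasing density relative to $\rho^+_{W^+}$, which proves (a).

Finally, $\int_{-t}^tp\le C\int_{-t}^tg_{2s_0}$ for all $t>0$, and so $\int\ell\,d\pi=\int pw\le CJ(2s_0)$. The Gaussian labels with $\sigma^-\le2s_0$ contribute at least $\rho^-([s_0,2s_0])J(2s_0)$ to this integral. This proves (c).
\end{proof}

\section{Finitely Many Constraints and the Limit Field}\label{s.reference}

\subsection{The Reference Systems}

Fix a Euclidean norm $|\cdot|$ on $\cP$. There is a linear map $u\mapsto u^L$ from $\cP$ to discrete harmonic functions on $\Z^d$ such that $1^L=1$ and $u^L(x)-u(x/L)\to0$ uniformly on $\cl\Lambda_L$; see Section~\ref{s.append}.

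Let $A\subset\cl\Lambda_L$, $n\ge0$ and $\eps>0$. For $s\in[0,\infty)^A$, let $T_s$ be the quadratic form $b_L^{-1}\sum_{x\in A}s_xu^L(x)^2$ on $\cP_n$. The \emph{reference system} with prior $\rho$ is
\[
\mathrm R^{n,\eps}_{A,\rho}(ds)\propto\det(\eps I+T_s)^{-1/2}\prod_{x\in A}\rho(ds_x).
\]
Changing $s_x$ is a rank one perturbation of $T_s$. So the conditional law of $s_x$ given the other coordinates is $\rho_W$, with $W$ equal to
\[
W^{n,\eps}_x(s)=\min_{u\in\cP_n,\ u^L(x)=1}\Big(\eps b_L|u|^2+\sum_{z\in A\setminus\{x\}}s_zu^L(z)^2\Big).
\]
We compare systems by the coupling argument of Holley \cite{Ho74}.

\begin{lem}\label{l.holley}
Suppose $\rho$ is supported in $[s_*,\infty)$ and has an atom at $s_*$. Let $\mathrm R$ be $\mathrm R^{n,\eps}_{A,\rho}$ or $\rho^{\otimes A}$. Let $(\theta_x)_{x\in A}$ be any random labels, and let $\sigma_x=\sigma(\theta_x)\ge s_*$.

Suppose that the law of $\sigma_x$ given the other labels is dominated by the $\mathrm R$-law of $s_x$ given the other coordinates, whenever $\sigma_z\le s_z$ for all $z\ne x$. Then $\sigma\preceq\mathrm R$.

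The same statement holds with the order between the two systems reversed. In that case $\mathrm R$ may also be conditioned on an event $\{\sum_xs_x\le t\}$ of positive probability.
\end{lem}

\begin{proof}
Resample the sites in cyclic order in both systems. Start the labels in equilibrium. Start $s$ from $\sigma$ in the first case and from the constant $s_*$ in the second. By hypothesis, the updates can be coupled so that the order is preserved. Each update of $s$ gives the value $s_*$ with probability at least $\rho(\{s_*\})$. The $s$-chain thus satisfies Doeblin's condition and converges to $\mathrm R$.
\end{proof}

If $A=\cl\Lambda_L$, then $W_x(s)\le W^{n+1,\eps}_x(s)\le W^{n,\eps}_x(s)$. Lemmas~\ref{l.single}(a) and~\ref{l.holley} give
\begin{equation}\label{e.chain}
\sigma^+\preceq\mathrm R^{n+1,\eps}_{A,\rho^+}\preceq\mathrm R^{n,\eps}_{A,\rho^+}\preceq(\rho^+)^{\otimes A}.
\end{equation}
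The last two relations hold for every $A$ and every prior as in Lemma~\ref{l.holley}. By \eqref{e.chain} and Lemma~\ref{l.given}(b),
\begin{equation}\label{e.apriori}
\E\min(1,\inner{\eta,F}^2)\le\sum_xN(F(x)^{-2}),\qquad N(t):=\int\min(1,s/t)\,\rho^+(ds).
\end{equation}
The function $N$ is regularly varying with index $-\alpha/2$. It is comparable to $\PP(\omega(0)^2>t)$, and $N(b_L)\le CL^{-d}$.

We next let $L\to\infty$ in the reference systems. For $U=\lambda D$ with $0<\lambda\le1$, let $P_{U,c}$ be the law of the finite measure $S=\sum_is_i\delta_{x_i}$, where $(x_i,s_i)$ is a Poisson process on $U\times(0,\infty)$ with intensity $c\,dx\,m(ds)$. By \eqref{e.m},
\begin{equation}\label{e.laplace}
\E_{P_{U,c}}\exp\Big(-\frac12\int f^2dS\Big)=\exp\Big(-c\int_U|f|^\alpha\Big).
\end{equation}
Let $T_S$ be the form $\int u^2dS$ on $\cP_n$. For $\eps\ge0$, put
\[
P^{n,\eps}_{U,c}(dS)\propto\det(\eps I+T_S)^{-1/2}P_{U,c}(dS),\qquad\cV^{n,\eps}(f,S)=\min_{u\in\cP_n}\Big(\eps|u|^2+\int(f-u)^2dS\Big).
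\]
Gaussian integration over $\cP_n$ and \eqref{e.laplace} show that the weight is integrable, even for $\eps=0$, and that
\begin{equation}\label{e.formula}
\E_{P^{n,\eps}_{U,c}}\,e^{-\cV^{n,\eps}(f,S)/2}=\frac{\int_{\cP_n}\exp\big(-\frac\eps2|u|^2-c\int_U|f+u|^\alpha\big)du}{\int_{\cP_n}\exp\big(-\frac\eps2|u|^2-c\int_U|u|^\alpha\big)du}.
\end{equation}
As $\eps\to0$, monotone convergence gives $P^{n,\eps}_{U,c}\to P^{n,0}_{U,c}$ in total variation. The right side of \eqref{e.formula} tends to its value at $\eps=0$. By a change of variables, this value is
\begin{equation}\label{e.dilate}
\Phi_n(f_{\lambda,c}),\qquad f_{\lambda,c}(x):=(c\lambda^d)^{1/\alpha}f(\lambda x).
\end{equation}

\begin{lem}\label{l.reflimit}
Let $\rho$ have intensity $c$, let $\eps>0$, and let $(A,U)$ be $(\cl\Lambda_L,D)$ or $(\Lambda_{\lambda L},\lambda D)$. The law of $b_L^{-1}\sum_{x\in A}s_x\delta_{x/L}$ converges weakly to $P_{U,c}$ under $\rho^{\otimes A}$, and to $P^{n,\eps}_{U,c}$ under $\mathrm R^{n,\eps}_{A,\rho}$. For $f\in C(\R^d)$, set
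\[
\cV_L^{n,\eps}(f,s)=\min_{u\in\cP_n}\Big(\eps|u|^2+b_L^{-1}\sum_{x\in A}s_x\big(f(x/L)-u^L(x)\big)^2\Big).
\]
Then the mean of $\exp(-\cV^{n,\eps}_L(f,s)/2)$ under $\mathrm R^{n,\eps}_{A,\rho}$ converges to \eqref{e.formula}.
\end{lem}

\begin{proof}
By Karamata's theorem, $L^d\int(1-e^{-st^2/2b_L})\rho(ds)\to c|t|^\alpha$ locally uniformly in $t$. So the Laplace functionals under the product measure converge to \eqref{e.laplace}. In particular the total mass is tight, and we may replace $u^L(x)$ by $u(x/L)$ with vanishing error. After this replacement, the determinant weight and $\exp(-\cV^{n,\eps}_L/2)$ are bounded continuous functions of the random measure.
\end{proof}

\subsection{Construction of the Limit Field}

For a finite measure $S$ on $D$, let $\cV^\infty(f,S)=\inf_{u\in\cP}\int(f-u)^2dS$.

\begin{prop}\label{p.limit}
There is a random purely atomic measure $S$ on $D$, whose law is the weak limit of $P^{n,0}_{D,1}$, such that $S\preceq P_{D,1}$ and
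\[
\Phi_n(f)\uparrow\Phi(f)=\E\,e^{-\cV^\infty(f,S)/2}\qquad\text{for all }f\in L^\alpha(D).
\]
The functional $\Phi$ is the characteristic functional of a linear process $\xi$, and
\begin{equation}\label{e.cont}
|\Phi(f)-\Phi(f')|^2\le2\int_D|f-f'|^\alpha .
\end{equation}
\end{prop}

\begin{proof}
Apply the last two relations of \eqref{e.chain} to a prior of intensity $1$ with an atom at $0$. The order between measures is preserved under weak limits of couplings. Letting $L\to\infty$ and then $\eps\to0$, we obtain
\[
P_{D,1}\succeq P^{0,0}_{D,1}\succeq P^{1,0}_{D,1}\succeq\cdots .
\]
Glue the couplings to get $\hat S\ge S_0\ge S_1\ge\cdots$, and let $S=\sum_is_i\delta_{x_i}$, with $s_i>0$, be the limit. By \eqref{e.laplace}, each $f\in L^\alpha(D)$ lies in $L^2(\hat S)$ almost surely. For fixed $u$, dominated convergence gives $\int(f-u)^2dS_n\downarrow\int(f-u)^2dS$. Hence $\cV^{n,0}(f,S_n)\downarrow\cV^\infty(f,S)$, and the formula for $\Phi$ follows from \eqref{e.formula}.

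Given $S$, let $X$ be the isonormal Gaussian process on $L^2(S)$. Let $\Pi$ be the orthogonal projection onto the complement of $\cP$ in $L^2(S)$. Define
\begin{equation}\label{e.xi}
\xi(f)=X(\Pi f),\qquad\xi_i=X(\Pi\1_{\{x_i\}}).
\end{equation}
Given $S$, the variable $\xi(f)$ is centered Gaussian with variance $\cV^\infty(f,S)$. So $\E e^{i\xi(f)}=\Phi(f)$. Finally, the left side of \eqref{e.cont} is at most $2(1-\Phi(f-f'))$, and $\Phi(f-f')\ge\exp(-\int_D|f-f'|^\alpha)$ because $S\le\hat S$.
\end{proof}

\section{A Sampling Inequality for Harmonic Functions}\label{s.sampling}

The bounds of the previous section do not exclude $S=0$. We now show that large variances do occur, and that there are enough of them to control all harmonic functions at once. Sums and maxima in this section run over lattice points.

\begin{prop}\label{p.sampling}
Let $O\subset D$ be open, let $K\subset O$ be compact, and let $\zeta>0$. There is $\eps_0>0$ such that for all large $L$, with probability at least $1-\zeta$,
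\[
\sum_{x\in LO}\sigma^-_xh(x)^2\ge\eps_0b_L\max_{LK}h^2\qquad\text{for every $h$ with $\Delta h=0$ on $LO$}.
\]
\end{prop}

Let $B(z,r)=z+[-r,r]^d$. Given $\tau>0$, call $(z,r)$ \emph{good} if
\[
\sum_{x\in B(z,4r)}\sigma^-_xh(x)^2\ge\tau b_r\max_{B(z,r)}h^2\qquad\text{for every $h$ with $\Delta h=0$ on $B(z,4r)$}.
\]
Let $Q(r,\tau)$ be the supremum of the conditional probability that $(z,r)$ is not good, given the labels outside $B(z,4r)$. The supremum is over those labels and over all $L$ and $z$ for which the sites of $B(z,4r)$ lie in $\Lambda_L$.

The induction starts from unique continuation off a sparse random set. Deterministic statements of this type are delicate, and they behave differently in $d=2$ and $d\ge3$ \cite{BLMS22}. For a random set, a dimension count is enough.

\begin{lem}\label{l.base}
For large $r$, we have $\lim_{\tau\to0}Q(r,\tau)\le C/r$.
\end{lem}

\begin{proof}
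By Lemma~\ref{l.single}(c), the set $\{x\in B(z,4r):\sigma^-_x\ge s_0\}$ dominates the union of $d+1$ independent Bernoulli sets $X_1,\dots,X_{d+1}$ of some density $c>0$. Let $H_i$ be the space of functions that are harmonic on $B(z,4r)$ and vanish on $X_1\cup\dots\cup X_i$. Put $r_i=4r-i\lfloor3r/(d+1)\rfloor$. Let $N_i$ be the number of sites of $B(z,r_i)$ at which some element of $H_i$ is non-zero.

Condition on $X_1,\dots,X_i$. For some $j\in(r_{i+1},r_i]$, the sphere $\{|x-z|_\infty=j\}$ contains at most $CN_i/r$ of these sites. By the maximum principle, the restriction of $H_i$ to $B(z,j)$ has dimension at most $CN_i/r$.

Order the sites of $B(z,j)$. Call $x$ \emph{new} if evaluation at $x$, as a functional on $H_i$, is not a linear combination of the evaluations at earlier sites of $X_{i+1}$. Whether $x$ is new is independent of whether $x\in X_{i+1}$. The new sites in $X_{i+1}$ give linearly independent functionals, so the expected number of new sites is at most $CN_i/(cr)$. Every element of $H_{i+1}$ vanishes at the sites that are not new. Thus $\E N_{i+1}\le(C/r)\E N_i$.

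Since $N_0\le Cr^d$, we get $\E N_{d+1}\le C/r$. With probability at least $1-C/r$, therefore, every harmonic function that vanishes on $X=\bigcup_iX_i$ vanishes on $B(z,r)$. For such $X$, finite dimensionality gives $\sum_Xh^2\ge c(X)\max_{B(z,r)}h^2$ with $c(X)>0$. For fixed $r$ there are only finitely many sets $X$, up to translation, and the lemma follows.
\end{proof}

\begin{lem}\label{l.step}
For large $r$ and $\tau\le1/4$,
\[
Q(10r,\tau)\le CQ(r,\tau)^2+C\exp\big(-c\min(r^d,\tau^{-\alpha/4})\big).
\]
\end{lem}

\begin{proof}
Put $R=10r$. Cover each of the spheres $\{|x-z|_\infty=2R\}$ and $\{|x-z|_\infty=3R\}$ by at most $C$ boxes $B(z',r)$ centered on it. The enlarged boxes $B(z',4r)$ lie in $B(z,4R)\setminus B(z,R)$. Those of the first sphere are disjoint from those of the second. So, except with probability $CQ(r,\tau)^2$, all boxes of one sphere are good. The maximum principle then gives
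\begin{equation}\label{e.shell}
\sum_{x\in B(z,4R)\setminus B(z,R)}\sigma^-_xh(x)^2\ge\tau b_r\max_{B(z,2R)}h^2
\end{equation}
for all $h$ harmonic on $B(z,4R)$. It remains to improve $b_r$ to $b_R$.

Condition on labels outside $B(z,R)$ that satisfy \eqref{e.shell}. Then $W_x(\sigma^-)\ge\tau b_r\ge c\tau b_R$ for all $x\in B(z,R)$, whatever the labels inside. Write $T(t)=\rho^-([t,2t])$. By Lemma~\ref{l.single}(b) and (c), given all other labels, the probability that $\sigma^-_x\ge4\tau b_R$ is at least
\[
cT\big(\max(4\tau b_R,s_0)\big)\ge cR^{-d}\min(R^d,\tau^{-\alpha/4}).
\]
Here we used $T(b_R)\ge cR^{-d}$ and Potter's bounds.

Partition $B(z,R)$ into boxes of side comparable to $\kappa R$, where $\kappa$ is a small constant. Except with probability $C\exp(-c\min(R^d,\tau^{-\alpha/4}))$, each box contains a site with $\sigma_x^-\ge4\tau b_R$. Suppose this happens. Let $h$ be harmonic on $B(z,4R)$, and put $I=\sum_{B(z,4R)}\sigma^-_xh(x)^2$. The gradient estimate \eqref{e.gradient} and \eqref{e.shell} give
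\[
\max_{B(z,R)}|h|\le\Big(\frac I{4\tau b_R}\Big)^{1/2}+C\kappa\Big(\frac I{\tau b_r}\Big)^{1/2}.
\]
Since $b_R\le Cb_r$, we can fix $\kappa$, independently of $r$ and $\tau$, so that the right side is at most $(I/\tau b_R)^{1/2}$. Then $(z,R)$ is good.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.sampling}]
Let $q>0$ be small. Choose $r_0$ large and then $\tau$ small. Lemma~\ref{l.base} gives $Q(r_0,\tau)\le q$, and Lemma~\ref{l.step} then gives $Q(10^kr_0,\tau)\le q$ for all $k$ by induction.

For large $L$, choose $r=10^kr_0$ between $cL$ and $10cL$, where $c=c(K,O)$ is small. Cover $LK$ by boxes $B(z,r)$ with $B(z,4r)\subset LO$. The number of boxes is bounded in terms of $K$ and $O$ alone. So all of them are good with probability at least $1-\zeta$, if $q$ is small enough. Since $b_r$ is comparable to $b_L$, the proposition follows.
\end{proof}

Let $0<\lambda<\lambda'<1$. Apply the proposition with $O=D\setminus\lambda\overline D$ and with $K$ a closed neighborhood of $\partial(\lambda'D)$. By the maximum principle, with probability at least $1-\zeta$,
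\begin{equation}\label{e.annulus}
\sum_{x\notin\Lambda_{\lambda L}}\sigma^-_xh(x)^2\ge\eps_0b_L\|h\|^2\quad\text{for all }h\in\cH_L,\qquad\text{where }\|h\|:=\max_{\Lambda_{\lambda'L}}|h|.
\end{equation}
This event depends only on the labels outside $\Lambda_{\lambda L}$.

\section{Convergence of the Laplacian Field}\label{s.convergence}

\begin{prop}\label{p.sandwich}
Let $f$ be bounded and continuous on $\R^d$, and put $v_L^\pm=b_L^{-1}\cV(f(\cdot/L),\sigma^\pm)$. For every $\lambda\in(0,1)$,
\[
\Phi(f_{1,c^+})\le\liminf_{L\to\infty}\E e^{-v_L^+/2}\le\limsup_{L\to\infty}\E e^{-v_L^-/2}\le\Phi(f_{\lambda,(1-\delta)^2}).
\]
\end{prop}

\begin{proof}
The middle inequality holds because $\sigma^-\le\sigma^+$. For the first, take $A=\cl\Lambda_L$ and note that $v^+_L\le\cV^{n,\eps}_L(f,s)$ whenever $\sigma^+\le s$. Apply \eqref{e.chain} and Lemma~\ref{l.reflimit}. Then let $\eps\to0$ and $n\to\infty$, using \eqref{e.dilate}. We prove the last inequality in three steps.

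\emph{Step 1: choice of parameters.} Let $A=\Lambda_{\lambda L}$, and fix $\lambda'\in(\lambda,1)$ and $\zeta>0$. Take $\eps_0$ and $\|\cdot\|$ from \eqref{e.annulus}. Let $\rho=(1-\delta)\rho^-+\delta\,\delta_0$, which has intensity $(1-\delta)^2$. By domination by product measures, there is $M$ such that, for large $L$,
\begin{equation}\label{e.mass}
\PP\Big(\sum_{x\in\cl\Lambda_L}\sigma^-_x>Mb_L\Big)\le\zeta,\qquad\sup_{n,\eps}\ \mathrm R^{n,\eps}_{A,\rho}\Big(\sum_{x\in A}s_x>Mb_L\Big)\le\zeta .
\end{equation}
For $\kappa>0$, Lemma~\ref{l.runge} provides $n$ and $C_\kappa$ such that each $h\in\cH_L$ has an approximant $u\in\cP_n$ with $\max_A|h-u^L|\le\kappa\|h\|$ and $|u|\le C_\kappa\|h\|$. If $\sum_As_x\le Mb_L$, Minkowski's inequality gives, for every $F$,
\begin{equation}\label{e.mink}
\Big(\eps|u|^2+b_L^{-1}\sum_As_x(F-u^L)^2\Big)^{1/2}\le\Big(b_L^{-1}\sum_As_x(F-h)^2\Big)^{1/2}+\kappa'\|h\|,
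\end{equation}
where $\kappa'=\kappa\sqrt M+C_\kappa\sqrt\eps$. We choose $\kappa$ small in terms of $\delta,\zeta,\eps_0,M,f$, which fixes $n$. We then let $\eps$ be any sufficiently small positive number. In this way $\kappa$ and $\kappa'$ are as small as needed below.

\emph{Step 2: domination.} Condition on labels outside $A$ that satisfy \eqref{e.annulus}. Let $x\in A$, and suppose that $\sum_As_z\le Mb_L$ and $s\le\sigma^-$ on $A\setminus\{x\}$. Then
\[
b_L^{-1}W_x(\sigma^-)\ge\tilde W:=\min_{h\in\cH_L,\ h(x)=1}\Big(\eps_0\|h\|^2+b_L^{-1}\sum_{A\setminus\{x\}}s_zh(z)^2\Big).
\]
We have $\eps_0\le\tilde W\le\eps_0+M$, where the upper bound comes from $h=1$. So the minimizer satisfies $\|h\|^2\le1+M/\eps_0$. Its approximant has $u^L(x)\ge1-\kappa\|h\|$. Using \eqref{e.mink} with $F=0$ and with $s_x$ replaced by $0$, we obtain
\[
\big(b_L^{-1}W^{n,\eps}_x(s)\big)^{1/2}\le\frac{\tilde W^{1/2}+\kappa'\|h\|}{1-\kappa\|h\|}\le\Big(\frac{\tilde W}{1-\delta}\Big)^{1/2}.
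\]
Thus $W_x(\sigma^-)\ge(1-\delta)W^{n,\eps}_x(s)$.

Let $\mathrm R'$ be $\mathrm R^{n,\eps}_{A,\rho}$ conditioned on $\{\sum_As_z\le Mb_L\}$. On $(0,\infty)$, its conditional law at $x$ has density relative to $\rho^-(dt)$ at most
\[
\frac{1-\delta}{\rho(\{0\})}\Big(1+\frac t{W^{n,\eps}_x(s)}\Big)^{-1/2}\le\sqrt{1-\delta}\,\Big(1+\frac t{W^{n,\eps}_x(s)}\Big)^{-1/2}\le\Big(1+\frac t{W_x(\sigma^-)}\Big)^{-1/2}.
\]
By Lemmas~\ref{l.single}(b) and~\ref{l.holley}, we can couple $s\sim\mathrm R'$ with the labels so that $s\le\sigma^-$ on $A$.

\emph{Step 3: comparison of variances.} Suppose also that $\sum_x\sigma^-_x\le Mb_L$, and let $h$ attain the minimum in $v_L^-$. It is an orthogonal projection of $f(\cdot/L)$ for the weights $\sigma^-$, so $\sum_x\sigma^-_xh(x)^2\le Mb_L\sup f^2$. By \eqref{e.annulus}, $\|h\|^2\le M\sup f^2/\eps_0$. Now \eqref{e.mink} gives
\[
\cV^{n,\eps}_L(f,s)^{1/2}\le(v^-_L)^{1/2}+\zeta .
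\]
The function $t\mapsto e^{-t^2/2}$ is $1$-Lipschitz. Accounting for the failure of \eqref{e.annulus} and for both events in \eqref{e.mass}, we conclude that
\[
\E e^{-v_L^-/2}\le\E_{\mathrm R^{n,\eps}_{A,\rho}}\,e^{-\cV^{n,\eps}_L(f,s)/2}+4\zeta .
\]
Let $L\to\infty$ and then $\eps\to0$. By Lemma~\ref{l.reflimit} and \eqref{e.dilate}, the right side tends to $\Phi_n(f_{\lambda,(1-\delta)^2})+4\zeta$. Since $\Phi_n\le\Phi$ and $\zeta$ is arbitrary, the proof is complete.
\end{proof}

We identify $F\in\R^{\cl\Lambda_L}$, extended by zero, with the step function $y\mapsto F(\lfloor Ly\rfloor)$ on $\R^d$.

\begin{theo}\label{t.laplacian}
Let $\gamma\in(\alpha,2]$ and $f\in L^\gamma(D)$. If $F_L\to f\1_D$ in $L^\gamma(\R^d)$, then $a_L^{-1}\inner{\eta,F_L}$ converges in law to $\xi(f)$. The convergence holds jointly for finitely many such sequences.
\end{theo}

\begin{proof}
Joint convergence follows from linearity. First let $f$ be bounded and continuous on $\R^d$, let $F_L=f(\cdot/L)$, and put $Y=a_L^{-1}\inner{\eta,F_L}$. By Lemma~\ref{l.given}, given the labels, $Y$ is a Gaussian of variance $v^-_L$ plus an independent symmetric variable of variance at most $v^+_L-v^-_L$. Therefore
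\[
\big|\E[e^{iY}\mid\theta]-e^{-v_L^-/2}\big|\le e^{-v_L^-/2}\min\Big(2,\frac{v_L^+-v_L^-}2\Big)\le3\big(e^{-v_L^-/2}-e^{-v_L^+/2}\big).
\]
The law of $Y$ does not depend on $\delta$ or $\lambda$. By \eqref{e.cont}, both outer terms in Proposition~\ref{p.sandwich} tend to $\Phi(f)$ as $\delta\to0$ and $\lambda\to1$. Hence $\E e^{iY}\to\Phi(f)$. The same holds for all multiples of $f$, which gives convergence in law.

For the general case, Potter's bounds give $N(b_L/t^2)\le CL^{-d}(|t|^{\alpha/2}+|t|^\gamma)$ for $t^2\le b_L$. For larger $t$ this holds because $N\le1\le CL^{-d}a_L^\gamma$. So \eqref{e.apriori} implies
\[
\E\min\big(1,b_L^{-1}\inner{\eta,F}^2\big)\le C\int_{\R^d}\big(|F|^{\alpha/2}+|F|^\gamma\big).
\]
Approximate $f$ in $L^\gamma(D)$ by bounded continuous functions, and use this estimate together with \eqref{e.cont}.
\end{proof}

\section{Proofs of the Main Theorems}\label{s.proofs}

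From now on $\delta$ is fixed. We treat the rescaled model first, since the case $d=2$ of Theorem~\ref{t.infinite} relies on it.

\subsection{The Rescaled Model}

\begin{proof}[Proof of Theorem~\ref{t.scaling}]
Proposition~\ref{p.limit} gives $\Phi$ and $\xi$. By \eqref{e.phirep},
\[
\overline\phi_L(\chi)=a_L^{-1}\inner{\eta,F_L},\qquad F_L(y)=-L^{-2}\sum_x\Gamma_L(x-y)\chi(x/L).
\]
By \eqref{e.green}, $F_L(y)+(G*\chi)(y/L)\to0$ uniformly on $\cl\Lambda_L$. Theorem~\ref{t.laplacian} gives joint convergence for finitely many test functions.

Since $\phi$ vanishes outside $\Lambda_L$, the sum defining $F_L$ may also be restricted to $x\in\Lambda_L$. Then $|F_L|\le C\sup|\chi|$, whatever the support of $\chi$. Apply Lemma~\ref{l.given}(b) to Fourier modes and integrate over frequencies. For $d/2<k'<k$, this gives
\[
\E\big[\|\overline\phi_L\|^2_{H^{-k'}}\mid\theta\big]\le Cb_L^{-1}\sum_x\sigma^+_x .
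\]
The right side is tight by \eqref{e.chain}. The supports of $\overline\phi_L$ lie in $\overline D$, so Rellich's theorem gives tightness in $H^{-k}$.

If $\alpha(d-2)<d$, choose $\gamma\in(\alpha,2]$ with $\gamma(d-2)<d$. By \eqref{e.green}, the functions $L^{d-2}\Gamma_L(\lfloor Lx\rfloor-\cdot)$ on $\cl\Lambda_L$ converge to $G(x-\cdot)\1_D$ in $L^\gamma$. Theorem~\ref{t.laplacian} applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.structure}]
We use the realization \eqref{e.xi}. Given $S$, the series $\sum_i\xi_if(x_i)$ converges to $\xi(f)$ in $L^2$, and $\xi(u)=0$ for $u\in\cP$.

\emph{Non-degeneracy.} We claim that, for $K\subset O\subset D$ with $K$ compact and $O$ open, almost surely there is $\eps>0$ with
\begin{equation}\label{e.contsampling}
\int_Ou^2\,dS\ge\eps\max_Ku^2\qquad\text{for all }u\in\cP .
\end{equation}
Let $S^-$ be a subsequential limit in law of $b_L^{-1}\sum_x\sigma^-_x\delta_{x/L}$. Apply Proposition~\ref{p.sampling} to the functions $u^L$, with a slightly larger compact set and a slightly smaller open set. By Skorokhod's representation we may pass to the limit, so $S^-$ has property \eqref{e.contsampling} with probability at least $1-\zeta$ for every $\zeta$. By \eqref{e.chain} and Lemma~\ref{l.reflimit}, $S^-\preceq P^{n,0}_{D,c^+}$ for all $n$. Hence $S^-\preceq(c^+)^{2/\alpha}S$, which proves the claim.

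Taking $u=1$ shows that the atoms of $S$ are dense in $D$. Suppose $\cV^\infty(f,S)=0$. Then some sequence in $\cP$ converges to $f$ in $L^2(S)$, and by \eqref{e.contsampling} it converges locally uniformly in $D$. So $f$ agrees at all atoms with a function harmonic in $D$. This is impossible for $f=\1_{\{x_i\}}$, for $f=G*\chi$, and for $f=G(x-\cdot)$. Thus $\xi_i$, $\Psi(\chi)$ and $\Psi(x)$ are almost surely non-zero. This proves (i) and (iii).

\emph{Non-Gaussianity.} Let $f=G*\chi$. The conditional variance $\cV^\infty(f,S)$ is positive and at most $\hat S(D)\sup_Df^2$. The positive stable variable $\hat S(D)$ is arbitrarily small with positive probability, so the conditional variance is not constant. By uniqueness of Laplace transforms, $\Psi(\chi)$ is not Gaussian.

\emph{Moments.} It is enough to show that $\E\,\cV^\infty(f,\hat S)^{d/2}<\infty$ for Lipschitz $f$. List the atoms of $\hat S$ by decreasing mass. Their positions $y_1,y_2,\dots$ are i.i.d.\ uniform in $D$ and independent of the masses. The masses are a constant times $t_i^{-2/\alpha}$, where $t_i$ are the arrival times of a standard Poisson process. Fix $k>d/\alpha$. By Minkowski's inequality, the total mass $M_k$ of all but the first $k$ atoms has a finite moment of order $d/2$.

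We remove the first $k$ atoms by harmonic interpolation. Choose orthonormal vectors $e,e'$ so that $z(y)=y\cdot e+i\,y\cdot e'$ satisfies $|z(y_l)-z(y_{l'})|\ge c_k|y_l-y_{l'}|$ for all $l,l'\le k$. A uniformly random pair has this property with positive probability if $c_k$ is small. Let $u\in\cP$ be the real part of the Newton interpolation polynomial in $z$ that takes the values $f(y_l)$ at $z(y_l)$, $l\le k$. Then
\[
\cV^\infty(f,\hat S)\le M_k\sup_D|f-u|^2,
\]
and $\sup_D|u|$ is at most a constant times the largest divided difference.

Divided differences on one or two nodes are bounded, since $f$ is Lipschitz. On $j\ge3$ nodes, apply the defining recursion repeatedly, each time to the two most distant nodes. This bounds the divided difference by the maximum, over orderings $w_1,\dots,w_j$ of its nodes, of
\[
C\prod_{l=3}^j\operatorname{diam}\{w_1,\dots,w_l\}^{-1}\le C\prod_{l=2}^j|w_l-w_1|^{-\frac{j-2}{j-1}}.
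\]
Here we used that the $l$-th diameter is at least $|w_l-w_1|^{(j-2)/(j-1)}|w_2-w_1|^{1/(j-1)}$. The $d$-th power of the right side is integrable over $D^j$. Independence of positions and masses completes the proof.
\end{proof}

\subsection{The Maximum}

\begin{proof}[Proof of Theorem~\ref{t.max}]
By \eqref{e.chain}, we can couple the labels with i.i.d.\ variables $\hat\sigma_x\ge\sigma^+_x$ of law $\rho^+$. We take $\eta$ independent of $\hat\sigma$ given the labels. Fix $\tau\in(0,1)$, and put
\[
B=\{x:\hat\sigma_x>\tau b_L\},\qquad\tilde\eta=a_L^{-1}\eta\1_{B^c}.
\]
Let $Y_x=(\hat\sigma_x/b_L)^{1/2}Z_x\1_{x\notin B}$, where the $Z_x$ are independent standard Gaussians. By Lemma~\ref{l.given}(b), the expectation of a convex function of $\tilde\eta$ is at most its expectation for the i.i.d.\ symmetric field $Y$. For large $L$, Karamata's theorem gives
\[
\E Y_x^2\le C\tau^{1-\alpha/2}L^{-d},\qquad\E Y_x^4\le C\tau^{2-\alpha/2}L^{-d}.
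\]

We first show that $\tilde\eta$ contributes little to the maximum over $\cl\Lambda_L$. If $d\ge3$, then $\sum\Gamma^4<\infty$ and $\sum_{|y|\le CL}\Gamma(y)^2\le CL$. Hence
\[
\E\max_x|\Gamma*Y(x)|^4\le\sum_x\E|\Gamma*Y(x)|^4\le C\tau^{2-\alpha/2}+CL^{2-d}.
\]
If $d=2$, put $t=\tau^{-1/4}$ and $Y'=Y\1_{|Y|\le1/t}$. By \eqref{e.green}, $\sum_{|y|\le CL}\Gamma_L(y)^2e^{|\Gamma_L(y)|}\le CL^2$. So $\E\exp(\pm t\,\Gamma_L*Y'(x))\le e^{Ct^2}$ for each $x$, and
\[
\E\max_x|\Gamma_L*Y(x)|\le\frac{C\log L+Ct^2}t+Ct^3\log L\sum_x\E Y_x^4\le C\tau^{1/4}\log L+Ct .
\]
In both cases, $\max|\Gamma_L*\tilde\eta|/\Gamma_L(0)\to0$ in probability as $L\to\infty$ and then $\tau\to0$.

For fixed $\tau$, the size of $B$ and the values of $a_L^{-1}\eta$ on $B$ are tight. The points of $B$ are at mutual distances of order $L$ in probability. On $\{|y|\le CL\}$ the ratio $\Gamma_L(y)/\Gamma_L(0)$ lies between $-o(1)$ and $1$, and it is $o(1)$ when $|y|$ is of order $L$. By \eqref{e.phirep}, in the same iterated limit,
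\[
\frac{\max_x\phi(x)}{a_L\Gamma_L(0)}-\max_{y\in B}\big(-a_L^{-1}\eta(y)\big)_+\to0\quad\text{in probability},
\]
where the maximum over the empty set is $0$.

Now tile $\R^d$ by cubes $I$ of side $\kappa$, and put $X_I=a_L^{-1}\sum_{x\in LI}\eta(x)$. We have
\[
\E\sum_I\Big(\sum_{x\in LI}\tilde\eta(x)\Big)^4\le\sum_x\E Y_x^4+3\Big(\sum_x\E Y_x^2\Big)^2\le C\tau^{2-\alpha}.
\]
For fixed $\tau$ and small $\kappa$, with high probability no set $LI$ contains two points of $B$. So the normalized maximum differs from $\max_I(-X_I)_+$ by a quantity that tends to zero in probability as $L\to\infty$ and then $\kappa\to0$.

By Theorem~\ref{t.laplacian}, $\max_I(-X_I)_+$ converges in law to $\max_I(-\xi(\1_I))_+$. Given $S$, the atoms with index $i>k$ make contributions to the $\xi(\1_I)$ whose fourth moments sum to at most $3(\sum_{i>k}s_i)^2$. The first $k$ atoms lie in different cubes when $\kappa$ is small. Also $\sum_i\xi_i^2<\infty$ almost surely, because its conditional mean is at most $S(D)$. It follows that $\max_I(-\xi(\1_I))_+\to\max_i(-\xi_i)_+$ in probability as $\kappa\to0$, and this limit is finite. It is positive because the $\xi_i$ are non-zero and sum to $\xi(1)=0$.
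\end{proof}

\subsection{Infinite Volume Limit}

\begin{proof}[Proof of Theorem~\ref{t.infinite}]
Let $B=[-\ell,\ell]^d\cap\Z^d$. Fix $\lambda<\lambda'<1$, and condition on labels outside $B$ that satisfy \eqref{e.annulus}. The density of $y=\eta|_B$ is proportional to $w_B(y)\prod_{x\in B}p(y_x)$, where $w_B(y)$ is the integral of $\prod_{z\notin B}q_{\theta_z}(\eta(z))$ over $\{\eta\in E_L:\eta|_B=y\}$. Pr\'ekopa's theorem and the computation \eqref{e.cosh} give
\[
e^{-|y|_*^2/2}\le\frac{w_B(y)}{w_B(0)}\le1,\qquad|y|_*^2:=\min_{e\in E_L,\ e|_B=y}\ \sum_{z\notin B}\frac{e(z)^2}{\sigma^-_z}=\sup_{h\in\cH_L}\frac{(\sum_By_xh(x))^2}{\sum_{z\notin B}\sigma^-_zh(z)^2}.
\]
Here $|y|_*^2$ is a quadratic form, and $|\1_x|_*^2\le(\eps_0b_L)^{-1}$ by \eqref{e.annulus}. Averaging first over the signs of $\omega$, we find
\[
\E\min\big(1,|\omega\1_B|_*^2\big)\le\sum_{x\in B}\E\min\Big(1,\frac{\omega(x)^2}{\eps_0b_L}\Big)\le C(\eps_0)\,|B|L^{-d}\to0 .
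\]
So $w_B(\omega)/w_B(0)\to1$ in $L^1$, uniformly in the conditioning. Since \eqref{e.annulus} has probability at least $1-\zeta$ with $\zeta$ arbitrary, the total variation claim follows.

If \eqref{e.criterion} holds, then $d\ge3$ and $\sum_yN(\Gamma(y)^{-2})<\infty$. The series $\Gamma*\omega$ converges by the three series theorem. By \eqref{e.apriori}, the part of \eqref{e.phirep} with $|y|_\infty>\ell$ tends to zero in probability as $\ell\to\infty$, uniformly in $L$. Convergence of $\phi$ follows from the first claim.

Suppose \eqref{e.criterion} fails. If $d=2$, then $\phi(0)/a_L$ converges to a non-zero limit by Theorems~\ref{t.scaling} and~\ref{t.structure}. Let $d\ge3$. By Lemma~\ref{l.given}(a), it is enough to show that $\cV(\Gamma,\sigma^-)\to\infty$ in probability.

Fix $M$ and a box $B$, and let $h$ be a minimizer for $\cV(\Gamma,\sigma^-)$. The function $\Gamma-h$ is harmonic on $\Lambda_L\setminus\{0\}$. Apply Proposition~\ref{p.sampling} to it, with the sets used for \eqref{e.annulus}. Outside an event of probability $\zeta$, the bound $\cV(\Gamma,\sigma^-)\le M$ forces $h=o(1)$ on $LK$. By the maximum principle, $h=o(1)$ on $B$, and then $\sum_B\sigma^-_y\Gamma(y)^2\le2M$ for large $L$.

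Given $\eta$, the labels are independent and $\theta_x$ depends only on $\eta(x)$. So the first claim shows that $\sigma^-|_B$ converges to $(\rho^-)^{\otimes B}$. Under $(\rho^-)^{\otimes\Z^d}$, the failure of \eqref{e.criterion} and the Borel--Cantelli lemma give $\sum_y\sigma^-_y\Gamma(y)^2=\infty$ almost surely. Letting $B\uparrow\Z^d$ and $\zeta\to0$ shows that $\PP(\cV(\Gamma,\sigma^-)\le M)\to0$.
\end{proof}

\section{Harmonic Estimates and the Decomposition of the Potential}\label{s.append}

\subsection{Discrete Harmonic Functions}

We use two classical estimates \cite[Chapters 4 and 6]{LL10}. The first is
\begin{equation}\label{e.green}
\Gamma(x)=G(x)+O(|x|^{-d}),\qquad\Gamma(x)\le\Gamma(0).
\end{equation}
The second says that, if $\Delta h=0$ on $B(z,2R)$, then
\begin{equation}\label{e.gradient}
|h(x)-h(x')|\le\frac{C|x-x'|}R\max_{B(z,2R)}|h|\qquad\text{for }x,x'\in B(z,R).
\end{equation}

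We now define $u^L$. Let $u\in\cP$ be homogeneous of degree $k$. By Taylor's formula, its discrete Laplacian has degree at most $k-4$. The discrete Laplacian maps the polynomials of degree at most $j+2$ onto those of degree at most $j$. So there is a discrete harmonic polynomial $\tilde u$ that differs from $u$ by terms of degree at most $k-2$. Set $u^L=L^{-k}\tilde u$ on a homogeneous basis of $\cP$, and extend linearly.

\begin{lem}\label{l.runge}
Let $0<\lambda<\lambda'<1$ and $\kappa>0$, and write $\|h\|=\max_{\Lambda_{\lambda'L}}|h|$. There are $n$ and $C_\kappa$ such that, for all large $L$ and all $h\in\cH_L$, some $u\in\cP_n$ satisfies
\[
\max_{\Lambda_{\lambda L}}|h-u^L|\le\kappa\|h\|,\qquad|u|\le C_\kappa\|h\| .
\]
\end{lem}

\begin{proof}
We may assume $\|h\|=1$. Let $\mathcal F$ be the set of harmonic functions on $\lambda'D$ that are bounded by $1$. By \eqref{e.gradient} and the Arzel\`a--Ascoli theorem, any sequence of such $h$ with $L\to\infty$ has, after rescaling, a subsequence that converges locally uniformly in $\lambda'D$. The limit is weakly harmonic, so it lies in $\mathcal F$. Hence for large $L$, every $h$ is within $\kappa/3$ on $\Lambda_{\lambda L}$ of a rescaled element of $\mathcal F$.

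The set $\mathcal F$ is relatively compact in $C(\lambda\overline D)$. By Walsh's theorem \cite{W29}, a function harmonic near a convex compact set is a uniform limit of harmonic polynomials on that set. So some finite subset of $\cP$ comes within $\kappa/3$ of every element of $\mathcal F$. For $u$ in this finite set and $L$ large, $u^L$ is within $\kappa/3$ of $u(\cdot/L)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.decomp}}

For an even function $r$ and $y>0$, write $k[r](y)=-r'(y)/y$. By \eqref{e.assumption}, $k[p]$ is bounded below by a positive constant on bounded intervals, and $k[p](y)\sim(1+\alpha)p(y)/y^2$. We split $p$ into three parts.

\emph{Gaussian labels.} Put
\[
r_1=\int_{s_0}^\infty g_s\,\rho^-(ds),\qquad\rho^-(ds)=(1-\delta)\frac{c_\alpha'}{c_\alpha}s^{-1/2}p(\sqrt s)\,ds\quad\text{on }[s_0,\infty).
\]
Then $k[r_1]=\int_{s_0}^\infty s^{-1}g_s\,\rho^-(ds)$. Substitute $s=y^2t$ and use dominated convergence, justified by Potter's bounds. With the derivative of the second identity in \eqref{e.m}, this gives $k[r_1]\sim(1-\delta)k[p]$. As $s_0\to\infty$, the function $k[r_1]$ decreases to zero uniformly. So we can fix $s_0$ such that $\rho^-([s_0,\infty))\le1-\sqrt{1-\delta}$ and
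\[
k_1:=k[p-r_1]
\]
is bounded below by a positive constant on bounded intervals. The function $k_1\sim\delta k[p]$ is regularly varying with index $-3-\alpha$.

\emph{Wide non-Gaussian labels.} Define
\[
M(y)=y^2\int_y^\infty k_1(t)t^{-3}dt,\qquad\mu(y)=-M'(y)=\frac{k_1(y)-2M(y)}y .
\]
Karamata's theorem gives $M\sim k_1/(5+\alpha)$. Also $\inf_{(0,y]}k_1\sim k_1(y)$ by \cite[Theorem 1.5.3]{BGT}. We can therefore fix $t_0$ such that $\mu>0$ on $[t_0,\infty)$ and $\inf_{(0,t_0]}k_1>2M(t_0)$. Put
\[
r_2(y)=\int_{t_0}^\infty(2t^2-y^2)\1_{|y|\le t}\,\mu(t)\,dt .
\]
Differentiating shows that $k[r_2]=y\mu+2M=k_1$ for $y>t_0$, and $k[r_2]=2M(t_0)$ for $y<t_0$.

The function $r_2$ is a mixture of the probability densities $q_t(y)=\frac3{10t^3}(2t^2-y^2)\1_{|y|\le t}$, with weight $\frac{10}3t^3\mu(t)\,dt$. This weight is asymptotic to $C_\alpha\delta\,p(t)\,dt$, where $C_\alpha$ depends only on $\alpha$. On its support, $(\log q_t)''\le-t^{-2}$, so $q_t/g_{t^2}$ is log-concave. Its maximum is its value at zero, which is $\frac35\sqrt{2\pi}<2$.

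\emph{Narrow non-Gaussian labels.} The remainder $r_3=p-r_1-r_2$ tends to zero at infinity. It has $k[r_3]=0$ on $(t_0,\infty)$ and $k[r_3]\ge c>0$ on $(0,t_0)$. Thus $r_3$ is non-negative and supported in $[-t_0,t_0]$. If $s_1\ge r_3(0)/c$, then $r_3/g_{s_1}$ is non-increasing in $|y|$. So $r_3$ is a mixture of the densities proportional to $g_{s_1}\1_{[-t,t]}$.

We assign to the three kinds of labels the pairs
\[
(\sigma^-,\sigma^+)=(s,\max(s,s_1)),\qquad(0,\max(t^2,s_1)),\qquad(0,s_1),
\]
respectively. Log-concavity of $q_\theta/g_{\sigma^+}$ is preserved when $\sigma^+$ is increased, so (a), (b) and (c) hold. The mass of $\{\sigma^+>s_1\}$ tends to zero as $s_1\to\infty$, so $\rho^+(\{s_1\})>0$ for large $s_1$. Finally, the wide non-Gaussian labels add $O(\delta)$ to the intensity $1-\delta$ of the Gaussian ones. This proves (d). \qed

\begin{thebibliography}{99}

\bibitem{BGT} N.~H. Bingham, C.~M. Goldie and J.~L. Teugels. \emph{Regular Variation}. Cambridge University Press, 1987.

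\bibitem{BK07} M.~Biskup and R.~Koteck\'y. Phase coexistence of gradient Gibbs states. \emph{Probab. Theory Related Fields} 139 (2007).

\bibitem{BS11} M.~Biskup and H.~Spohn. Scaling limit for a class of gradient fields with nonconvex potentials. \emph{Ann. Probab.} 39 (2011).

\bibitem{B21} S.~Buchholz. Phase transitions for a class of gradient fields. \emph{Probab. Theory Related Fields} 179 (2021).

\bibitem{BCS26} S.~Buchholz, C.~Cotar and F.~Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field. arXiv:2608.14526.

\bibitem{BLMS22} L.~Buhovsky, A.~Logunov, E.~Malinnikova and M.~Sodin. A discrete harmonic function bounded on a large portion of $\Z^2$ is constant. \emph{Duke Math. J.} 171 (2022).

\bibitem{CD09} F.~Caravenna and J.-D. Deuschel. Scaling limits of $(1+1)$-dimensional pinning models with Laplacian interaction. \emph{Ann. Probab.} 37 (2009).

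\bibitem{CCH16} A.~Chiarini, A.~Cipriani and R.~S. Hazra. Extremes of some Gaussian random interfaces. \emph{J. Stat. Phys.} 165 (2016).

\bibitem{CDH19} A.~Cipriani, B.~Dan and R.~S. Hazra. The scaling limit of the membrane model. \emph{Ann. Probab.} 47 (2019).

\bibitem{CHR18} A.~Cipriani, R.~S. Hazra and W.~M. Ruszel. The divisible sandpile with heavy-tailed variables. \emph{Stochastic Process. Appl.} 128 (2018).

\bibitem{H04} G.~Harg\'e. A convex/log-concave correlation inequality for Gaussian measure and an application to abstract Wiener spaces. \emph{Probab. Theory Related Fields} 130 (2004).

\bibitem{Ho74} R.~Holley. Remarks on the FKG inequalities. \emph{Comm. Math. Phys.} 36 (1974).

\bibitem{LL10} G.~F. Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{S20} F.~Schweiger. The maximum of the four-dimensional membrane model. \emph{Ann. Probab.} 48 (2020).

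\bibitem{Se24} M.~Sellke. Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality. arXiv:2402.18737.

\bibitem{T21} E.~Thoma. Thermodynamic and scaling limits of the non-Gaussian membrane model. arXiv:2112.07584.

\bibitem{W29} J.~L. Walsh. The approximation of harmonic functions by harmonic polynomials and by harmonic rational functions. \emph{Bull. Amer. Math. Soc.} 35 (1929).

\bibitem{Wo21} J.~Wolff. Sur les s\'eries $\sum A_k/(z-\alpha_k)$. \emph{C. R. Acad. Sci. Paris} 173 (1921).

\end{thebibliography}

\end{document}
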